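\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\head}{head}
\newcommand{\cS}{\mathcal S}
\newcommand{\NP}{$\mathcal{NP}$}
\newcommand{\PiP}{$\Pi$-\textsc{Planarity}}
\newcommand{\SR}{\textsc{Synchronized Realization}}

\title{A Complexity Dichotomy for Planarity with Crossing Patterns\\
with Applications to Simultaneous Embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{crossing pattern} $\Pi$ is a finite set of colors with a symmetric conflict relation. The problem \PiP{} asks whether an edge-colored graph can be drawn such that no two edges with conflicting colors cross. Planarity, \textsc{Partial Planarity}, \textsc{Hierarchical Partial Planarity} and \textsc{Simultaneous Embedding with Fixed Edges} (\textsc{SEFE}) for any fixed number of graphs are all of this form. We determine the complexity of \PiP{} for every pattern. It is solvable in polynomial time if each connected component of $\Pi$ is bipartite or \emph{hierarchical}, and it is \NP-complete otherwise.

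Bipartite patterns can always be satisfied. Hierarchical patterns describe a simultaneous embedding of two graphs with weighted common edges, together with further edges that may cross common edges up to a given weight. Thus, unless $\mathcal P=\mathcal{NP}$, this one problem accounts for all non-trivial tractable patterns. We solve it without connectivity assumptions. As applications, we classify \textsc{SEFE} for every way in which the input graphs may share edges, and we solve \textsc{Hierarchical Partial Planarity} for arbitrary graphs with arbitrarily many levels.
\end{abstract}

\section{Introduction}

A drawing of a non-planar network must contain crossings, but not all crossings do the same harm. The backbone of a network should stay free of crossings, whereas minor connections may cross each other. Wires on the same layer of a chip must be disjoint, while wires on different layers need not be. When several versions of a graph are displayed in turn, a crossing matters only if both edges are visible at the same time. In each case there are a few kinds of edges and a rule that says which kinds must not cross. Such rules have been studied one at a time. Our aim is to classify all of them.

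A \emph{pattern} $\Pi$ is a finite graph, possibly with loops, whose vertices are called \emph{colors}. Adjacent colors \emph{conflict}. A color is \emph{strict} if it conflicts with itself and \emph{loose} otherwise. The input of \PiP{} is a graph with a color of $\Pi$ on each edge. The question is whether it has a \emph{valid} drawing, that is, one in which no two edges with conflicting colors cross.

One strict color gives ordinary planarity. Adding a loose color that conflicts with it gives \textsc{Partial Planarity}, where a prescribed subgraph must be uncrossed. \textsc{Simultaneous Embedding with Fixed Edges} (\textsc{SEFE}) asks for planar drawings of graphs $G_1,\dots,G_k$ that agree on shared vertices and edges. Here the color of an edge is the set of graphs containing it, and two colors conflict if they intersect.

We call a pattern \emph{hierarchical} if its strict colors can be divided into \emph{common}, \emph{left} and \emph{right} ones (each class may be empty), and there are integer \emph{weights} $\omega(c)\ge 1$ for the common colors and integer \emph{thresholds} $\tau(w)\ge 0$ for the loose colors, such that the conflicts are exactly the following.
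\begin{compactitem}
\item Any two colors that are common or left conflict, and so do any two that are common or right.
\item A loose color $w$ conflicts with a common color $c$ if $\omega(c)>\tau(w)$.
\end{compactitem}
A valid drawing is then a \textsc{SEFE} of two graphs in which each loose edge is routed across sufficiently light common edges only.

The last condition is naturally expressed in the dual of the common graph. We therefore introduce an auxiliary problem, \SR. It asks for a planar embedding in which given pairs of vertices have opposite edge orders, and at the same time for a compatible dual graph that satisfies connectivity and distance constraints. The precise definition is in Section~\ref{sec:sr}.

\subsection{Related Work}

We group earlier work by the three subjects on which this paper builds.

\paragraph{Forbidden Crossings.}
In \textsc{Weak Realizability}, the pairs of edges that must not cross are listed individually. Kratochv\'il showed that this problem is \NP-hard~\cite{Kra91}, and Schaefer, Sedgwick and \v{S}tefankovi\v{c} showed that it is in \NP~\cite{SSS03}. Schaefer related many notions of planarity by reductions, with \textsc{SEFE} for two graphs in a central position~\cite{Sch13}, and he solved \textsc{Partial Planarity} in polynomial time~\cite{Sch14}. The view of these problems as restrictions of \textsc{Weak Realizability} is taken from his work and from Gassner et al.~\cite{GJPSS06}. Angelini and Bekos introduced \textsc{Hierarchical Partial Planarity}, which has three levels of edges, and solved it when the two most important levels form a biconnected graph~\cite{AB19}. Da Lozzo et al.\ studied a different restriction, in which the crossings are prescribed exactly and form small components~\cite{DDMMPR24}.

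\paragraph{Simultaneous Embedding.}
\textsc{SEFE} is \NP-complete for three graphs~\cite{GJPSS06}. This remains true in the \emph{sunflower} case, where each edge belongs to one graph or to all three~\cite{ADN15}. Bl\"asius and Rutter introduced \textsc{Simultaneous PQ-Ordering} and used it to solve \textsc{SEFE} for two biconnected graphs with a connected intersection~\cite{BR16}. Building on ideas of Carmesin, Fulek and T\'oth solved \textsc{Atomic Embeddability}, which removes the assumption of biconnectivity~\cite{FT22}. Bl\"asius, Fink and Rutter obtained quadratic time by means of \textsc{Synchronized Planarity}~\cite{BFR23}. Several cases with a disconnected intersection are solved in~\cite{BR15,BKR18}, in part by linear equations over $\mathbb F_2$. The general problem for two graphs is still listed as open by Depian et al.~\cite{DFFGPR26}.

\paragraph{Graph Realization.}
Whitney described all graphs that have the same cycles as a given graph~\cite{Whi33}. A digraph with a given cycle space can be found in polynomial time if one exists~\cite{BC80}. Realizations in which prescribed edge sets are connected were introduced by Carmesin to study dual graphs of 2-complexes~\cite{Car17}, and were investigated further by Turner~\cite{Tur26}. We use this idea together with distance constraints and with equations that tie the realization to an embedding.

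\subsection{Contribution and Outline}

Our main result is the following dichotomy (Theorem~\ref{thm:main}), in which a loop counts as an odd cycle. \emph{If every connected component of $\Pi$ is bipartite or hierarchical, then \PiP{} is solvable in polynomial time. Otherwise, it is \NP-complete.}

Section~\ref{sec:prelim} collects the tools we need. In Section~\ref{sec:hard} we characterize hierarchical patterns by three obstructions and show that each causes hardness in a connected non-bipartite pattern. One obstruction is the known sunflower case. The other two need new reductions, one of which works even when all colors are loose.

In Section~\ref{sec:sr} we solve \SR{} in three stages. The first reduces the maximum degree to~3. Its operations and potential function follow~\cite{FT22,BFR23}, and our task is to carry the dual graph through them. The second stage separates the blocks of the dual graph, and the third describes each block by linear equations. Section~\ref{sec:appl} derives the dichotomy and its consequences. Since hierarchical patterns include \textsc{SEFE} for two arbitrary graphs, the algorithm covers that problem as well. Section~\ref{sec:concl} lists open questions.

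\section{Preliminaries}
\label{sec:prelim}

We treat drawings in Section~\ref{sec:drawings}, embedding trees in Section~\ref{sec:trees}, cycle spaces in Section~\ref{sec:real} and distances in Section~\ref{sec:dist}.

\subsection{Drawings and Rotations}
\label{sec:drawings}

Graphs to be drawn have no loops but may have parallel edges. Subdividing an edge into two edges of the same color does not change the answer to \PiP, so our hardness results also hold for simple graphs. Drawings are on the sphere, piecewise linear and in general position. In particular, no edge passes through a vertex. The \emph{rotation} of a vertex is the clockwise circular order of its half-edges. A choice of rotations for all vertices is \emph{planar} if it comes from a drawing without crossings. A closed curve, possibly crossing itself, has two \emph{sides}: two points are on the same side if a curve between them crosses it an even number of times.

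Fix three vertices $t_1,t_2,t_3$ of a drawn graph. A \emph{tripod} $T$ consists of three paths, its \emph{legs}, that lead from a center to $t_1,t_2,t_3$ and share no other vertex. Let $o(T)\in\mathbb F_2$ be the number of crossings between distinct legs, plus~1 if the legs leave the center in the clockwise order $1,2,3$. For two tripods $T$ and $T'$, let $\chi(T,T')$ count the crossings between a leg of $T$ and a leg of $T'$ that end in different vertices. The next lemma is a standard parity argument.

\begin{lemma}\label{lem:tripod}
If $T$ and $T'$ share only the vertices $t_1,t_2,t_3$, then $o(T)+o(T')\equiv 1+\chi(T,T')\pmod 2$.
\end{lemma}
\begin{proof}
The tripods form three curves between their centers. The claim says that the number of crossings between distinct curves is even if and only if the curves have opposite orders at the two centers. Exchanging two curves at a center changes both the parity and the order there. Deforming a curve while keeping its ends preserves the parity, because a curve that is pulled over a center crosses both other curves. Using these moves we reach a drawing without crossings, where the orders are opposite.
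\end{proof}

\begin{lemma}[\cite{BFR23}]\label{lem:curve}
For every crossing-free drawing of a bipartite graph without isolated vertices, there is a simple closed curve that separates the two vertex classes and crosses each edge exactly once.
\end{lemma}
\begin{proof}
Put a new vertex into each face and join it to the vertices of the first class on the boundary of that face. The new edges form a connected graph, since two faces that share an edge share a vertex of the first class. Take the boundary of a thin neighborhood of a spanning tree of this graph.
\end{proof}

\subsection{Embedding Trees}
\label{sec:trees}

The possible rotations of a vertex $u$ of a biconnected planar graph are represented by a PQ-tree, its \emph{embedding tree}. Its P- and Q-nodes correspond to the P- and R-nodes of the SPQR-tree whose skeletons contain $u$, and it can be computed in polynomial time~\cite[Section~2.5]{BR16}.

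\begin{lemma}\label{lem:embtree}
Let $K$ be a connected planar graph of maximum degree $d\ge4$, and let $u$ be a vertex of degree $d$ that is not a cutvertex. In polynomial time we can find one of the following.
\begin{compactenum}[(i)]
\item A set $P$ of half-edges at $u$ with $2\le|P|\le d-2$ that is consecutive in every planar embedding.
\item A vertex $v\ne u$ of degree $d$ such that each component of $K-u-v$ is attached by exactly one edge to $u$ and exactly one edge to $v$.
\end{compactenum}
\end{lemma}
\begin{proof}
Consider the embedding tree of $u$ in its block. If it has an edge between inner nodes, take for $P$ the leaves on one side. If it is a single Q-node, take two neighboring leaves. Otherwise, it stems from a P-node with poles $u,v$ and $d$ virtual edges. Each virtual edge contributes at least one edge at either pole. As $d$ is the maximum degree, each contributes exactly one, and the poles have no further edges.
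\end{proof}

We also use that a permutation preserves some circular order if and only if all its cycles have the same length~\cite[Lemma~2]{BR16}.

\subsection{Realizations of Cycle Spaces}
\label{sec:real}

Let $D$ be a digraph with arc set $F$, where loops and parallel arcs are allowed. Paths, cycles and connectivity refer to the underlying graph. A set $S\subseteq F$ is identified with the subgraph formed by its arcs and their end vertices $V(S)$. Each arc $f$ gives two mutually \emph{inverse steps}: the step $f$ from its tail to its head, and the step $f^{-1}$ in the other direction. Their vectors in $\mathbb Q^F$ are the unit vector of $f$ and its negative. The \emph{cycle space} of $D$ is the space of all circulations.

A \emph{realization} of a subspace $B\subseteq\mathbb Q^F$ is a connected digraph with arc set $F$ and cycle space $B$. In polynomial time one can find a realization or decide that there is none; this is the recognition of network matrices~\cite{BC80}. All realizations have the same cycles as arc sets, and hence the same loops and blocks. Here each loop and each bridge is a block of its own.

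A \emph{decomposition} is a tree whose nodes are digraphs, called \emph{skeletons}. Each skeleton is a \emph{bond} (one or more arcs between two vertices), a \emph{polygon} (a cycle of length at least~3), or triconnected. Adjacent skeletons share one \emph{virtual} arc. They are composed by identifying the two copies of this arc, tail with tail and head with head, and deleting it.

Each skeleton has \emph{variants} with the same cycle space. A bond or a triconnected skeleton is either kept or has all its arcs reversed. In a polygon we fix a direction of traversal and permute the arcs arbitrarily, keeping forward arcs forward and backward arcs backward. This includes reversing all arcs. A decomposition \emph{represents} all digraphs composed from variants of its skeletons. They all have the same cycle space.

\begin{lemma}\label{lem:whitney}
Let $D$ consist of one block that is not a loop. Its SPQR-tree, taken without Q-nodes and with arbitrarily directed virtual arcs, represents all realizations of the cycle space of $D$.
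\end{lemma}
\begin{proof}
A block with at most two arcs is a single bond, and the claim is clear. Otherwise, Whitney's theorem says that every graph with the same cycles arises by reordering the polygons and choosing, for each virtual arc, one of the two ways to identify its copies~\cite{Whi33,BW88}. Reversing all skeletons on one side of a virtual arc switches this choice. Thus every underlying graph of a realization occurs. As any two arcs lie on a common cycle, the underlying graph and the cycle space determine the directions up to reversing all arcs, which amounts to reversing all skeletons.
\end{proof}

Let $A$ be the set of non-virtual arcs on one side of a virtual arc $e$. The paths in $A$ between the ends of $e$ are exactly the non-empty intersections of $A$ with cycles not contained in $A$. So, as arc sets, \emph{these paths are the same in all represented digraphs}.

\subsection{Bottleneck Distances}
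\label{sec:dist}

Suppose the arcs of $D$ have weights in $\{1,2,\dots\}\cup\{\infty\}$. The \emph{distance} $\dist(v,w)$ is the least $\tau\ge0$ such that some path from $v$ to $w$ uses only arcs of weight at most $\tau$. It is zero only for $v=w$, and it satisfies the ultrametric inequality
\[
\dist(u,w)\le\max\{\dist(u,v),\dist(v,w)\}.
\]
The classes of vertices at mutual distance at most $\tau$ are the \emph{$\tau$-components}.

\begin{lemma}\label{lem:round}
There is a map $\gamma$ that selects a vertex $\gamma(Q)\in Q$ from every vertex set $Q$ of odd size, such that $\dist(\gamma(Q),\gamma(Q'))\le\tau$ whenever $Q\mathbin{\triangle}Q'$ has an even number of vertices in each $\tau$-component.
\end{lemma}
\begin{proof}
The $\tau$-components for all $\tau$ form a rooted tree under inclusion, whose leaves are the single vertices. Fix an order on the children of each node. Starting at the root, always descend to the first child that contains an odd number of vertices of $Q$. This ends in a vertex $\gamma(Q)\in Q$. If $Q$ and $Q'$ have equal parities on all $\tau$-components, they also have equal parities on all unions of them. The two descents therefore reach the same $\tau$-component.
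\end{proof}

\section{Hard Patterns}
\label{sec:hard}

Throughout this section, $\Pi$ is connected and not bipartite. We first identify what prevents $\Pi$ from being hierarchical and then prove hardness in each case.

\subsection{Three Obstructions}

Let $N(c)$ be the set of colors that conflict with $c$. It contains $c$ exactly if $c$ is strict. An \emph{obstruction} is one of the following.
\begin{compactdesc}
\item[(O1)] Conflicting colors $p,q$ such that neither of $N(p)$ and $N(q)$ contains the other.
\item[(O2)] Strict colors $r,a,b,c$ such that $r$ conflicts with $a,b,c$ and no two of $a,b,c$ conflict.
\item[(O3)] Strict colors $r,a,b$ and a loose color $w$ such that $r$ conflicts with $a,b,w$, the colors $a$ and $w$ conflict, and $b$ conflicts with neither $a$ nor $w$.
\end{compactdesc}

\begin{lemma}\label{lem:classify}
The pattern $\Pi$ is hierarchical if and only if it has no obstruction. In this case suitable classes, weights and thresholds can be computed in polynomial time.
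\end{lemma}
\begin{proof}
In a hierarchical pattern, conflicting colors have nested neighborhoods. Among any three strict colors two conflict. If two strict colors do not conflict, they are left and right, and so neither conflicts with a loose color. Hence there is no obstruction.

Conversely, assume there is no obstruction, and choose $r$ with $|N(r)|$ maximum. Since (O1) does not occur, $N(p)\subseteq N(r)$ for all $p\in N(r)$. As $\Pi$ is connected, $r$ conflicts with all colors, including itself. Two loose colors cannot conflict, since they would form (O1). Call a strict color common if it conflicts with all strict colors, and let $M$ be the set of the other strict colors.

Conflict is transitive on $M$. Indeed, suppose $c\in M$ conflicts with $a,b\in M$, while $a$ and $b$ do not conflict. Then $N(a),N(b)\subseteq N(c)$. There is a strict color $d\notin N(c)$, and $r,a,b,d$ form (O2). So conflict is an equivalence relation on $M$. It has at most two classes, again because (O2) does not occur. Call them left and right.

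Suppose a loose color $w$ conflicts with $a\in M$. Since $w\in N(a)\setminus N(w)$, we have $N(w)\subseteq N(a)$. A strict color $b\notin N(a)$ then gives (O3). Thus loose colors conflict only with common colors.

The neighborhoods of the common colors form a chain. Put $\omega(c)=|N(c)|$. Let $\tau(w)$ be the largest weight of a common color outside $N(w)$, or $0$ if there is none. Then $w$ conflicts with $c$ exactly if $\omega(c)>\tau(w)$.
\end{proof}

\subsection[NP-Completeness]{$\boldsymbol{\mathcal{NP}}$-Completeness}

We reduce from \textsc{$C_6$-Retraction}, which is \NP-complete~\cite{FHH99}. Its input is a bipartite graph $R$ containing a cycle $v_0\dots v_5$. It asks for a \emph{retraction}, that is, a map $\varphi\colon V(R)\to\mathbb Z_6$ with $\varphi(v_i)=i$ that sends adjacent vertices to values differing by~1. We may assume that $R$ is connected. We call its two vertex classes \emph{even} and \emph{odd}, such that $v_i$ has the parity of $i$. Every retraction respects these parities. Indices are taken modulo~6.

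\begin{lemma}\label{lem:o1}
If $\Pi$ contains (O1), then \PiP{} is \NP-hard.
\end{lemma}
\begin{proof}
Choose $x\in N(p)\setminus N(q)$ and $y\in N(q)\setminus N(p)$; possibly $x=q$ or $y=p$. Put $c_i=p$ for even $i$ and $c_i=q$ for odd $i$.

The \emph{frame} consists of the cycle $v_0\dots v_5$, a new vertex $n$, and six \emph{spokes} $nu_iv_i$ with new vertices $u_i$. Our graph contains one copy of each frame edge in every color of $\Pi$. For a subgraph $T$ of the frame, $T^c$ denotes its copy of color $c$. We add a vertex $s$ and edges $v_is$ of color $c_i$. The path $nu_iv_is$ of color $c_i$ is the \emph{meridian} $M_i$.

Finally, we add the remaining vertices of $R$ and a vertex $m_e$ for each edge $e$ of $R$. We join $m_e$ to each end of $e$ by a \emph{link}, which is a path with $4|E(R)|$ edges. The colors of a link alternate between $x$ and $q$ if its end in $R$ is odd, and between $y$ and $p$ if it is even.

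\textbf{From a retraction to a drawing.}
Draw $v_0\dots v_5$ as a regular hexagon with center $s$ and straight edges $v_is$. Draw the spokes and all parallel copies outside the hexagon without crossings. The segments from $s$ to the midpoints of the sides divide the hexagon into six convex kites, where kite $i$ contains $v_i$. Place each further vertex $v$ of $R$ inside kite $\varphi(v)$. For $e=vw$, place $m_e$ on the segment between the kites $\varphi(v)$ and $\varphi(w)$. Choose these points in general position and draw the links straight.

A link in kite $i$ crosses only other links in this kite and the edge $v_is$, so it has at most $2|E(R)|$ crossings. We can therefore reserve two consecutive edges of the link for each crossing and choose which of them takes part in it. In odd kites we let every crossing be between $x$ and $q$, and in even kites between $y$ and $p$. The drawing is valid.

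\textbf{The order of the meridians.}
Now consider any valid drawing. We show that $M_0,\dots,M_5$ leave $n$ in this or the reverse order. Fix $i$ and $j=i\pm2$. We define three tripods with legs ending in $v_{i-1}$, $v_{i+1}$ and $u_j$.
\begin{compactitem}
\item $T$ has center $n$ and runs along the spokes.
\item $U$ has center $v_j$ and consists of the edge $v_ju_j$ and the cycle $v_0\dots v_5$ without $v_i$.
\item $W$ has center $v_i$ and consists of the edges $v_iv_{i\pm1}$ of color $c_i$ and an arbitrary auxiliary curve $\varepsilon$ from $v_i$ to $u_j$ in general position.
\end{compactitem}
If $c$ and $c'$ conflict, Lemma~\ref{lem:tripod} gives $o(T^c)+o(U^{c'})=1$. Hence $o(T^c)$ is the same for two colors with a common neighbor. Since $\Pi$ is connected and not bipartite, any two colors are joined by a walk of even length. So $o(T^c)$ does not depend on $c$, and $o(T^c)+o(U^c)=1$ for every $c$.

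Take $c=c_{i+1}$. Two more applications of Lemma~\ref{lem:tripod} show that $\chi(T^c,W)+\chi(U^c,W)$ is odd. The two edges of $W$ of color $c_i$ cross no edge of color $c$. Thus $\varepsilon$ has an odd number of crossings with the cycle $Z$ formed by the legs of $T^c$ and $U^c$ that end in $v_{i\pm1}$. In other words, $v_i$ and $u_j$ lie on different sides of $Z$. The meridians $M_i$ and $M_j$ meet $Z$ only in $n$, so they leave $n$ on different sides of $Z$.

We conclude that, around $n$, the meridians $M_{i-1}$ and $M_{i+1}$ separate $M_i$ from both $M_{i-2}$ and $M_{i+2}$. As this holds for all $i$, no two meridians of equal parity are neighbors around $n$, and the neighbors of $M_i$ are $M_{i-1}$ and $M_{i+1}$.

\textbf{From a drawing to a retraction.}
Meridians of different parity do not cross. Neither do $M_i$ and $M_{i+2}$, since they stay on different sides of $M_{i-1}\cup M_{i+1}$. Remove self-crossings of the meridians by taking shortcuts. The resulting six simple curves divide the sphere into six lunes. Let $\Omega_i$ be the open region consisting of the $i$th curve, without its ends, and the two adjacent lunes. The odd regions are the components of the complement of the even curves, and vice versa.

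Each vertex $v$ of $R$ lies in a unique region $\Omega_{\varphi(v)}$ of its own parity. We have $\varphi(v_i)=i$, because $M_i$ starts in $\Omega_i$ and cannot leave it before reaching $s$. The link at an odd vertex cannot cross an even meridian, since $x$ and $q$ both conflict with $p$. Symmetrically, the link at an even vertex cannot cross an odd meridian. For $e=vw$ we thus get $m_e\in\Omega_{\varphi(v)}\cap\Omega_{\varphi(w)}$. Regions of different parity intersect only if their indices differ by~1, so $\varphi$ is a retraction.
\end{proof}

\begin{lemma}\label{lem:o3}
If $\Pi$ contains (O3), then \PiP{} is \NP-hard.
\end{lemma}
\begin{proof}
Extend $R$ by a wheel with center $n$ and rim $u_0\dots u_5$, a vertex $s$, and the edges $u_iv_i$ and $v_is$. Subdivide some of the new edges such that the resulting graph $J$ is bipartite. A \emph{folding} of $J$ is obtained by identifying vertices of $R$ that lie in the same class, keeping all edges.

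\textbf{Retractions and planar foldings.}
Given a retraction $\varphi$, identifying each vertex $v$ of $R$ with $v_{\varphi(v)}$ gives a planar folding. Conversely, consider a planar folding. If it identified $v_i$ with $v_{i+2}$, there would be disjoint paths from $u_i$ to $u_{i+2}$ and from $u_{i+1}$ to $u_{i+3}$ outside the wheel, the latter using $s$ if necessary. Together with the wheel they would contain a subdivision of $K_5$. So the $v_i$ remain distinct.

The new edges and the cycle $v_0\dots v_5$ form a subdivision of a triconnected planar graph, whose embedding is unique up to reflection. For each of its faces we can choose $i$ such that no $v_j$ other than $v_i$ and $v_{i+1}$ lies on the boundary. Map each vertex of $R$ that is drawn inside this face to $i$ or $i+1$, according to its parity. Map the vertices identified with $v_j$ to $j$. This is a retraction.

\textbf{The colored graph.}
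Let $V_1,V_2$ be the classes of $J$. For $k=1,2$, take a star of color $r$ with center $z_k$ and one leaf $e_k$ for each edge $e$ of $J$. Join $e_1$ to $e_2$ by an edge of color $b$. For each $v\in V_k$, add a vertex $v$ and join it to $e_k$ for all edges $e$ of $J$ incident to $v$. These edges get color $w$ if $v$ belongs to $R$, and color $a$ otherwise. We show that this graph has a valid drawing if and only if $J$ has a planar folding.

In a valid drawing, the edges of colors $r$ and $b$ form non-crossing paths from $z_1$ to $z_2$. Hence the two centers induce the same circular order on $E(J)$ up to reversal. Suppose the edges of two vertices $v,v'\in V_k$ alternate in this order. Then a 4-cycle through $z_k$ and $v$ and a 4-cycle through $z_k$ and $v'$ cross at $z_k$ and share no other vertex. They must cross again, which is possible only with two edges of color $w$. So $v$ and $v'$ belong to $R$.

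Identify all such pairs. In the resulting folding, no two vertices of the same class alternate. To see this, place $E(J)$ on a circle and represent each vertex by the convex hull of its edges. The folded vertices of a class are the components of the union of its hulls. We can thus draw one class inside and the other outside the circle, and the folding is planar.

Conversely, take a crossing-free drawing of a folding and the curve from Lemma~\ref{lem:curve}. For $k=1,2$, keep the part of the drawing on the side of $V_k$, put $e_k$ where $e$ meets the curve, and draw the star of $z_k$ on the other side. Place these two crossing-free drawings disjointly on one sphere. Separate identified vertices by small displacements, which creates only crossings between edges of color $w$. The rotations of $z_1$ and $z_2$ are opposite, so the edges of color $b$ can be added without crossing each other or the stars. They may cross all other edges, and the drawing is valid.
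\end{proof}

\begin{theorem}\label{thm:hard}
If a connected pattern $\Pi$ is neither bipartite nor hierarchical, then \PiP{} is \NP-complete.
\end{theorem}
\begin{proof}
The problem is a special case of \textsc{Weak Realizability} and thus in \NP~\cite{SSS03}. By Lemma~\ref{lem:classify}, $\Pi$ has an obstruction. Restricted to the four colors of (O2), the problem is sunflower \textsc{SEFE} for three graphs, which is \NP-hard~\cite{ADN15}. Lemmas~\ref{lem:o1} and~\ref{lem:o3} cover the other obstructions.
\end{proof}

\section{Synchronized Realization}
\label{sec:sr}

An instance of \SR{} consists of the following.
\begin{compactitem}
\item A subspace $B\subseteq\mathbb Q^F$, given by generators, and weights $\omega\colon F\to\{1,2,\dots\}\cup\{\infty\}$.
\item A family $\cS$ of subsets of $F$.
\item A list of \emph{demands} $(f,f',\tau)$, where $\tau\ge0$ is an integer and $f,f'\in F$ are loops, that is, their unit vectors lie in $B$.
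\item A graph $H$ without isolated vertices, with a step on every half-edge. The two halves of an edge carry inverse steps.
\item A set of \emph{pipes}. A pipe is a pair of vertices of $H$ with a bijection between their half-edges, such that matched half-edges carry inverse steps. Pipes are disjoint, and every vertex of degree at least~4 belongs to one.
\end{compactitem}
A \emph{solution} consists of planar rotations for $H$ and a realization $D$ of $B$ with four properties.
\begin{compactenum}
\item The two ends of each pipe have opposite rotations under its bijection.
\item Every rotation is \emph{closed}, meaning that its steps form a closed walk in $D$.
\item Every set in $\cS$ is connected in $D$.
\item For every demand $(f,f',\tau)$, the vertices of $f$ and $f'$ have distance at most $\tau$ in $D$.
\end{compactenum}

For a vertex $u$ of $H$, let $F(u)$ be the set of arcs used by its steps. We call $u$ \emph{balanced} if the vectors of its steps sum to an element of $B$. Then, in every realization, equally many of these steps start and end at each vertex. Whenever $H$ is non-planar or has an unbalanced vertex, there is no solution and we reject. We assume that this test is made after every change to the instance.

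We reduce the degrees in $H$ in Section~\ref{sec:degree}, separate the blocks of $D$ in Section~\ref{sec:glue} and handle a single block in Section~\ref{sec:block}.

\subsection{Reducing the Degree}
\label{sec:degree}

Consider a crossing-free drawing of a union $J$ of components of $H$. A \emph{labeling} assigns a vertex of $D$ to each face, such that the step of each half-edge leads from the label of the face preceding it to the label of the face following it in clockwise order.

\begin{lemma}\label{lem:label}
Suppose $J$ has planar, closed rotations. If $J$ is connected, or if the set of arcs used by its steps is connected in $D$, then $J$ has a labeled drawing with these rotations.
\end{lemma}
\begin{proof}
A closed rotation assigns a vertex of $D$ to each of its angles. As the halves of an edge carry inverse steps, consecutive angles along a face boundary receive the same vertex. This settles the connected case.

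In general, the labels of a component are exactly the end vertices of the arcs it uses. We can thus order the components such that each shares a label with an earlier one, and add them in this order. A new component is inserted into a face with the shared label, using one of its own faces with that label as its outer face.
\end{proof}

A \emph{star} is a connected graph in which all edges are incident to one vertex, its center. A \emph{dipole} consists of internally disjoint paths between two \emph{poles}. We use four operations.

\begin{compactdesc}
\item[Cut.] Let the vertices of a component be partitioned into two non-empty sets that induce connected subgraphs. Replace the component by the two graphs obtained by contracting either set to a single vertex, omitting the edges inside that set. Half-edges keep their steps, and the two new vertices form a pipe.
\item[Join.] Let $uu'$ be a pipe between different components. Assume that these are stars with centers $u$ and $u'$, or that the first is a dipole with pole $u$. Add $F(u)$ to $\cS$, delete $u$ and $u'$, and fuse each pair of matched edges into one edge.
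\item[Split.] Let $uu'$ be a pipe, and let $P$ be a set of half-edges at $u$ as in Lemma~\ref{lem:embtree}(i). Replace $u$ by an edge $u_1u_2$, where $u_1$ receives $P$ and $u_2$ the other half-edges. Split $u'$ accordingly, and create the pipes $u_1u_1'$ and $u_2u_2'$. Add an arc $g$ of weight $\infty$ to $F$. The new half-edges carry the step $g$ at $u_1$ and $u_2'$, and $g^{-1}$ at $u_2$ and $u_1'$. Add the sum of the vectors of the steps at $u_1$ as a generator of $B$.
\item[Remove.] Let a component be a dipole whose poles form a pipe. The pipe defines a permutation $\pi$ of its paths. Reject if the cycles of $\pi$ do not all have the same length. Otherwise, add $F(w)$ to $\cS$ for every vertex $w$ of the component, and delete the component and its pipes.
\end{compactdesc}

\begin{lemma}\label{lem:ops}
Each operation preserves the existence and the non-existence of a solution.
\end{lemma}
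\begin{proof}
We start with two observations. First, two components with opposite rotations at the ends of a pipe can be fused there without crossings, keeping all other rotations. Second, suppose a simple closed curve in a labeled drawing crosses each edge at most once. Collapsing either side of the curve to a point gives two crossing-free drawings. The rotations of the two new vertices are opposite. They are also closed, as witnessed by the labels of the faces along the curve.

\textbf{Cut.} The component has a labeled drawing by Lemma~\ref{lem:label}. As both vertex sets are connected, the edges between them form a cycle in the planar dual. This gives the curve for the second observation. The converse follows from the first observation.

\textbf{Join.} An old solution yields a new one by the first observation; $F(u)$ is connected because the rotation of $u$ is closed. Conversely, take a new solution, and let $J$ be the graph obtained from the two components. It has a labeled drawing by Lemma~\ref{lem:label}: for two stars it uses exactly the arcs in $F(u)$, and for a dipole it is connected. We need a simple closed curve that crosses exactly the fused edges, once each, and separates the two former components. For two stars it is given by Lemma~\ref{lem:curve}. A dipole without its pole $u$ is a tree, and we take the boundary of a thin neighborhood of this tree. Now apply the second observation.

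\textbf{Split.} In an old solution, the steps of $P$ form a walk. Add $g$ to $D$ as an arc from the end of this walk to its start. This realizes the new space. Splitting $u$ and $u'$ in the embedding gives closed rotations that satisfy both new pipes. Conversely, contract the two new edges and delete $g$ from $D$. The arc $g$ is not a bridge, and the vectors of the new space that vanish at $g$ form the old space. Since $g$ has weight $\infty$ and lies in no set of $\cS$, the other conditions are unaffected.

\textbf{Remove.} Let $u$ and $v$ be the poles. The embeddings of the dipole correspond to the circular orders of its paths at $u$, and the pipe is satisfied exactly if $\pi$ preserves this order. So rejection is correct. Moreover, all added sets are connected in every old solution.

Conversely, take a new solution. Pipes of degree~2 impose no condition, and a balanced vertex $w$ of degree~2 has a closed rotation if $F(w)$ is connected. Hence all half-edges of a path that point towards $v$ carry steps with the same start and the same end. Because of the pipe $uv$, this start and end are the same for all paths in one cycle of $\pi$.

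Choose one path from each cycle. The cycles have equal length, $u$ is balanced and $F(u)$ is connected. So the steps of the chosen paths at $u$ form a connected Eulerian digraph. Let $P_1\dots P_r$ be the order of these paths in an Euler tour. The circular order
\[
P_1\dots P_r\quad\pi(P_1)\dots\pi(P_r)\quad\pi^2(P_1)\dots\pi^2(P_r)\quad\dots
\]
is preserved by $\pi$ and gives closed rotations at both poles.
\end{proof}

\begin{lemma}\label{lem:degree}
In polynomial time, we can either reject an instance or compute an equivalent one in which $H$ has maximum degree at most~3.
\end{lemma}
\begin{proof}
A pipe whose ends have degree $d\ge4$ gets potential $2d-7$ if both ends are cutvertices, and $d-3$ otherwise. All other pipes get potential~$0$. Note that Cut does not change which old vertices are cutvertices, and its two new vertices are not cutvertices. While the maximum degree $d$ is at least~4, choose a pipe $uu'$ of degree $d$.

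Suppose both ends are cutvertices. Let $K$ be the component of $u$, and apply Cut to each component of $K-u$. This makes $u$ the center of a star whose other vertices are all new. Do the same for $u'$, and Join the two stars. The degrees of the pipes created at $u$ form a partition of $d$ into at least two parts, and each of these pipes has an end outside the stars that is not a cutvertex. Their total potential is therefore at most $d-4$. The same holds at $u'$, and $2(d-4)<2d-7$.

Otherwise, say $u$ is not a cutvertex, and apply Lemma~\ref{lem:embtree}. In case~(i) we Split. Neither $u_1$ nor $u_2$ is a cutvertex, so the new pipes have total potential $d-4$. The other pipes keep their potentials.

In case~(ii) we apply Cut to each component of $K-u-v$. This creates only pipes of degree~2 and leaves a dipole with poles $u$ and $v$. If $u'=v$, we Remove the dipole. If not, $u'$ lies in another component and we Join at $uu'$. The effect on that component is to rename $u'$ to $v$ and subdivide some of its edges. Two pipes of potential $d-3$ are thus replaced by one of potential at most $2d-7$.

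In every case the total potential decreases. Initially it is linear in $|E(H)|$. Each round adds $\mathcal O(d)$ edges and sets and at most one arc, and it does not increase the maximum degree. The running time is therefore polynomial.
\end{proof}

Now let $H$ have maximum degree at most~3. We add all sets $F(u)$ to $\cS$, which loses no solution. The rotation of a vertex is then automatically closed if it has degree at most~2 or if all its steps are loops.

For each vertex $u$ of degree~3, name its steps $a,b,c$ and introduce a variable $x_u\in\mathbb F_2$. It is $0$ for the rotation $abc$ and $1$ for $acb$. Since $u$ is balanced, there are two cases in which its steps are not all loops. Either they form a triangle, or one of them, which we take to be $b$, is a loop, while $a$ and $c$ lead in opposite directions between the same two vertices. In both cases we call $u$ a \emph{triple} of the block containing $a$ and $c$. Its rotation is closed if and only if
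\begin{equation}\label{eq:triple}
\text{$b$ starts at the end of $a$ if $x_u=0$, and at the end of $c$ if $x_u=1$.}
\end{equation}

The remaining conditions on $H$ are linear. A pipe of degree~3 fixes $x_u+x_{u'}$. Two blocks of $H$ cannot alternate around a vertex of degree at most~3, so planarity can be checked in each block of $H$ separately. There every P- and R-node of the SPQR-tree has two embeddings, and these are chosen independently. The rotation of a vertex with three edges in the block is determined by exactly one such node. We call the resulting linear equations over $\mathbb F_2$ the \emph{embedding equations}.

It remains to find a solution $x$ of the embedding equations and a realization $D$ that satisfies $\cS$, the demands and~\eqref{eq:triple}.

\subsection{Gluing the Blocks}
\label{sec:glue}

A realization arises by realizing its blocks and gluing them in a tree-like way. Seen from one block, every other block is attached at a single vertex. We show that each block may choose these vertices on its own. The choices of different blocks need not describe a common tree.

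\begin{lemma}\label{lem:glue}
Let $D_1,\dots,D_m$ be disjoint connected weighted digraphs, and let $V$ be the union of their vertex sets. Let $\cS$ be a family of subgraphs of their union, each of which has a connected or empty intersection with every $D_i$. Let demands $(v,v',\tau)$ with $v,v'\in V$ be given. Assume that for every $i$ there is a map $z_i\colon V\to V(D_i)$ that is the identity on $D_i$, is constant on every other $D_j$, and has the following properties.
\begin{compactenum}[(a)]
\item If $S\in\cS$ meets $D_i$, then $z_i(V(S))\subseteq V(S)$. Otherwise, $z_i$ is constant on $V(S)$.
\item For every demand $(v,v',\tau)$, the distance of $z_i(v)$ and $z_i(v')$ in $D_i$ is at most $\tau$.
\end{compactenum}
Then, by $m-1$ identifications of vertices from different components, we can obtain a digraph in which every $S\in\cS$ is connected and $\dist(v,v')\le\tau$ for every demand.
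\end{lemma}
\begin{proof}
We use induction on $m$. The case $m=1$ is immediate.

\textbf{Choosing two digraphs.}
Take two of the digraphs for which the family $\sigma$ of members of $\cS$ meeting both is as large as possible. Let $K$ be the set of all indices $k$ such that every member of $\sigma$ meets $D_k$. Then $|K|\ge2$, and each member of $\cS\setminus\sigma$ meets at most one $D_k$ with $k\in K$.

Form an auxiliary graph on $\{1,\dots,m\}$. Two indices are joined by an edge of cost~$0$ for every member of $\cS\setminus\sigma$ that meets both digraphs, and by an edge of cost $\tau$ for every demand $(v,v',\tau)$ between them. Let $\tau^*$ be the least value such that two indices in $K$ are joined by a path of edges of cost at most $\tau^*$. Among all such paths take one with the fewest edges, and let $i,j\in K$ be its ends. If there is no such path, put $\tau^*=\infty$ and take any distinct $i,j\in K$.

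\textbf{Adjusting the other maps.}
We ensure that $z_k(D_i)=z_k(D_j)$ for every $k\ne i,j$. If $k\notin K$, this already holds by~(a), since some member of $\sigma$ misses $D_k$.

Let $k\in K$. By its minimality, the chosen path avoids $k$. Also, no member of $\cS\setminus\sigma$ used on the path meets $D_k$. Such a member would miss $D_j$, and we could end the path earlier at $k$. So (a) and~(b) give $\dist(z_k(D_i),z_k(D_j))\le\tau^*$, which is trivial if $\tau^*=\infty$. If $\tau^*=0$, we are done.

Otherwise, let $C$ be the set of indices reachable from $i$ by edges of cost less than $\tau^*$. Then $C\cap K=\{i\}$. A member of $\cS\setminus\sigma$ that meets a digraph with index in $C$ meets only such digraphs. Hence $z_k(D_l)$ is within distance $\tau^*$ of $z_k(D_i)$, and thus of $z_k(D_j)$, for all $l\in C$. Redefine $z_k(D_l)$ to be $z_k(D_j)$ for all $l\in C$.

Property~(a) is preserved, as every member of $\sigma$ contains $z_k(D_j)$, and every other affected member lies entirely in the digraphs with index in $C$. A demand with both ends in these digraphs now satisfies~(b) trivially. A demand with exactly one end there has $\tau\ge\tau^*$, so it still satisfies~(b) by the ultrametric inequality.

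\textbf{Merging.}
Identify $z_i(D_j)$ and $z_j(D_i)$ into one vertex $g$. A member of $\cS$ that meets both $D_i$ and $D_j$ contains both these vertices, so its intersection with the merged digraph is connected. With $\gamma$ from Lemma~\ref{lem:round} for the merged digraph, define its map by
\[
z(v)=\gamma\bigl(\{z_i(v)\}\mathbin{\triangle}\{z_j(v)\}\mathbin{\triangle}\{g\}\bigr).
\]
This is the identity on the merged digraph and is constant on each of the others.

If $S$ meets neither $D_i$ nor $D_j$, then $z$ is constant on $V(S)$. If it meets $D_i$ but not $D_j$, then $z_j$ equals $g$ on $V(S)$, and so $z=z_i$ there. The opposite case is symmetric. If it meets both, then $z_i(v)$, $z_j(v)$ and $g$ belong to $S$ for all $v\in V(S)$. This proves~(a). For a demand $(v,v',\tau)$, each of the pairs $z_i(v),z_i(v')$ and $z_j(v),z_j(v')$ lies in one $\tau$-component, so Lemma~\ref{lem:round} gives~(b). We can now apply the induction hypothesis.
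\end{proof}

Return to our instance. We compute a realization of $B$, and reject if there is none. Let $F_1,\dots,F_m$ be the arc sets of its blocks, and let $B_1,\dots,B_m$ be their cycle spaces.

Fix a block $F_i$ that is not a loop. Its \emph{traces} are the non-empty sets $S\cap F_i$ with $S\in\cS$. Declare two other blocks equivalent if some $S\in\cS$ meets both but misses $F_i$, and take the generated equivalence relation. Its classes are the \emph{anchors} of $F_i$. A trace $S\cap F_i$ \emph{belongs} to every anchor that contains a block met by $S$. Each demand becomes a demand between the anchors containing its two loops.

A \emph{configuration} of $F_i$ consists of a realization $D_i$ of $B_i$, a vertex of $D_i$ as the position of each anchor, and values $x_u$ for the triples of $F_i$, such that the following hold.
\begin{compactdesc}
\item[(C1)] Every trace is connected.
\item[(C2)] Every anchor lies on all traces that belong to it.
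\item[(C3)] The demands between anchors are satisfied in $D_i$.
\item[(C4)] Every triple satisfies~\eqref{eq:triple}, where a loop $b$ is located at its anchor.
\end{compactdesc}

\begin{lemma}\label{lem:local}
The instance has a solution if and only if all blocks that are not loops have configurations whose values $x_u$ together extend to a solution of the embedding equations.
\end{lemma}
\begin{proof}
Given a solution $D$, let $D_i$ be its block with arc set $F_i$. Project each vertex of $D$ to the vertex at which its paths to $D_i$ first reach $D_i$. This fixes the arcs of $F_i$ and collapses every other arc. So the projection is constant on each anchor, it maps each $S\in\cS$ that meets $F_i$ onto its trace, and it does not increase distances. We obtain a configuration.

Conversely, the positions of the anchors define maps $z_i$ as in Lemma~\ref{lem:glue}. For a loop $D_i$ there is only one possible map, and it satisfies (a) and~(b). For each triple $u$ with a loop $b$, add to $\cS$ the edgeless subgraph consisting of the vertex of $b$ and the vertex where $b$ has to start by~\eqref{eq:triple}. It satisfies~(a) by (C4) and because $F(u)\in\cS$. The digraph from Lemma~\ref{lem:glue} has cycle space $B_1\oplus\dots\oplus B_m=B$ and satisfies $\cS$, the demands and~\eqref{eq:triple}.
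\end{proof}

\subsection{Solving a Single Block}
\label{sec:block}

We now describe the values $x_u$ that occur in configurations of one block. We start with the decomposition from Lemma~\ref{lem:whitney} and first get rid of its large polygons.

Let $\mu$ be a polygon with $k\ge4$ arcs. Every represented digraph is a ring of $k$ \emph{pieces}, one for each arc of $\mu$. Consecutive pieces meet in a \emph{junction}, and the two junctions of a piece are its \emph{poles}. Choosing another variant of $\mu$ permutes the pieces and changes nothing inside them.

Let $P$ be a set of pieces with $2\le|P|\le k-2$. We \emph{divide} $\mu$ along $P$ by replacing it with two polygons that share a new virtual arc. One contains the arcs of $P$ and traverses the new arc forward; the other contains the remaining arcs and traverses it backward. The new decomposition represents exactly those previously represented digraphs in which $P$ is consecutive. We call $P$ \emph{safe} if for every configuration with a represented digraph there is such a configuration with the same values $x_u$ in which $P$ is consecutive.

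\begin{lemma}\label{lem:safe}
For every polygon with $k\ge4$ arcs, a safe set can be found in polynomial time.
\end{lemma}
\begin{proof}
An arc set \emph{meets} a piece if it has an arc in it, and it \emph{spans} the piece if it contains a path between the poles inside the piece. By Section~\ref{sec:real}, neither property depends on the represented digraph. Hence the distance $c(A)$ between the poles within a piece $A$ does not depend on it either.

\textbf{Sets forced by the traces.}
Let $S$ be a trace, or the union of two traces that belong to the same anchor. Then $S$ is connected in every configuration. If it meets at least two pieces, each of them has a pole on $S$, and the junctions on $S$ are joined by spanned pieces. So the spanned pieces form an interval of the ring, possibly degenerated to a junction, and all other pieces met by $S$ are adjacent to this interval.

It follows that every set $P$ that contains all pieces spanned by $S$ and only pieces met by $S$ is consecutive. If such a set with $2\le|P|\le k-2$ exists, it is safe. We can therefore assume that each such $S$ is either \emph{local}, meeting only one piece, or \emph{global}, spanning at least $k-1$ pieces. A global set contains all junctions, whatever the order of the pieces.

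\textbf{Assigning anchors to pieces.}
Call an anchor \emph{local} if a local trace belongs to it, and \emph{floating} otherwise. All local traces of an anchor lie in one piece, since the union of two of them cannot be global. This piece is the \emph{home} of the anchor.

For anchors $z,z'$, let $\theta(z,z')$ be the least $\tau\ge0$ such that they are joined by a chain of demands with thresholds at most $\tau$, or $\infty$ if there is no chain. Then $\theta$ satisfies the ultrametric inequality, and (C3) says that $\dist(z,z')\le\theta(z,z')$ for all $z,z'$. Let $\rho(z)$ be the minimum of $\theta(z,z')$ over all local anchors $z'$. Number the pieces. The home of a floating anchor $z$ is the lowest-numbered home of a local anchor attaining $\rho(z)$. If there are no local anchors, put $\rho(z)=\infty$ and let the first piece be the home of all anchors.

Given a configuration, move every floating anchor $z$ that lies outside its home to the nearer pole of its home. Break ties in favor of the pole that comes first in the direction of traversal. The anchor moves by distance at most $\rho(z)$. Condition (C2) is preserved, since all its traces are global. Condition (C4) is preserved as well. Indeed, if the step $b$ of a triple is a loop, the arcs of $a$ and $c$ are equal or parallel. They form a local trace, so the anchor of $b$ is local.

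To check (C3), let $t=\theta(z,z')$. If $t\ge\max\{\rho(z),\rho(z')\}$, both anchors move by at most $t$. Otherwise, $z$ and $z'$ have the same $\theta$-values to all local anchors, so both are floating and have the same home $A$. If one of them is within distance $t$ of $A$, then both are, and again both move by at most $t$. If not, they have the same distances to the poles of $A$ and move to the same pole. In every case their distance stays at most $t$.

We may thus assume that every anchor lies in its home. When permuting the pieces, we let each anchor move with its home. This preserves (C1) and (C2), as all traces are local or global. It preserves (C4), as a triangle lies within one piece when $k\ge4$. It also preserves the distance between any two vertices of one piece. Only the demands between anchors with different homes restrict the order.

\textbf{Choosing two neighboring pieces.}
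For distinct pieces $A,A'$, let $\theta(A,A')$ be the minimum of $\theta(z,z')$ over all anchors with homes $A$ and $A'$, respectively, or $\infty$ if there are none. Let $X$ be a piece with minimum $c(X)$.

Suppose $\theta(A,A')<c(X)$ for some $A\ne A'$. Then there is a path from $A$ to $A'$ that spans no piece. It contains only one junction, so $A$ and $A'$ are neighbors, and $\{A,A'\}$ is safe.

Otherwise, choose $A\ne X$ with minimum $\tau=\theta(X,A)$. We claim that $\{X,A\}$ is safe. Some pole of $A$ is within distance $\tau$ of a pole of $X$. Take $X$ out of the ring and reinsert it at this pole of $A$. Let $D^\circ$ be the ring without $X$, closed up by identifying the poles of $X$. It is the same before and after the move.

Consider anchors with different homes, and let $t$ be their $\theta$-value. Since $t\ge c(X)$, the poles of $X$ lie in one $t$-component. So two vertices of pieces other than $X$ have distance at most $t$ exactly if they do in $D^\circ$. If one of the homes is $X$, then $t\ge\tau$. The old and the new place of $X$ then lie in the same $t$-component of $D^\circ$. In both cases the distance of the anchors stays at most $t$.
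\end{proof}

\begin{lemma}\label{lem:linear}
For each block that is not a loop, we can compute in polynomial time a linear system over $\mathbb F_2$ whose solutions, restricted to the variables $x_u$, are exactly the values occurring in configurations of this block.
\end{lemma}
\begin{proof}
Divide polygons along safe sets until all are triangles. This takes linearly many divisions and preserves the possible values $x_u$. Now each skeleton $\mu$ has two variants, selected by a variable $y_\mu\in\mathbb F_2$. Let $D_y$ be the resulting digraph.

Let $W$ be the quotient of $\mathbb F_2^{F_i}$ by the span of the cycles. It does not depend on $y$. Write $[f]$ for the class of an arc and $\langle S\rangle$ for the span of the classes of the arcs in $S$. Fix an arc $f_0$. For a vertex $v$ of $D_y$, let $p(v)\in W$ be the class of any path from $\tail(f_0)$ to $v$.

We claim that $p(\tail f)$ is an affine function of $y$ for every arc $f$. The same then holds for $p(\head f)=p(\tail f)+[f]$. For a virtual arc $e$, let $[e]$ be the class of a path between its ends. By Section~\ref{sec:real}, it does not depend on $y$. The tree provides a sequence $f_0=e_0,e_1,\dots,e_r=f$ in which $e_{j-1}$ and $e_j$ belong to a common skeleton $\mu_j$. Tails are identified with tails in the composition. So $p(\tail f)$ is the sum over $j$ of the classes of the arcs on a path from $\tail(e_{j-1})$ to $\tail(e_j)$ in the chosen variant of $\mu_j$. The $j$th summand depends only on $y_{\mu_j}$, and every function of one bit is affine. This proves the claim and shows how to compute the functions.

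For each anchor $z$, introduce an unknown $q_z\in W$. For each trace $S$, fix an arc $f_S\in S$. The system consists of the following conditions, all of which are affine in $x$, $y$ and $q$.
\begin{align}
p(\tail f)+p(\tail f_S)&\in\langle S\rangle&&\text{for each trace $S$ and each $f\in S$,}\label{eq:l1}\\
q_z+p(\tail f_S)&\in\langle S\rangle&&\text{for each trace $S$ that belongs to $z$,}\label{eq:l2}\\
q_z+q_{z'}&\in\langle\{f:\omega(f)\le\tau\}\rangle&&\text{for each demand $(z,z',\tau)$,}\label{eq:l3}\\
p(\text{start of }b)&=p(\text{end of }a)+x_u[c]&&\text{for each triple $u$.}\label{eq:l4}
\end{align}
If $b$ is a loop with anchor $z$, the left side of~\eqref{eq:l4} stands for $q_z$.

When each $q_z$ has the form $p(v)$, these conditions are exactly (C1)--(C4). For~\eqref{eq:l4}, note that in a triangle exactly one of $abc$ and $acb$ is a closed walk, and that $[c]\ne0$. So every configuration with digraph $D_y$ gives a solution.

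Conversely, take a solution and consider $D_y$. Each $q_z$ equals $\sum_{v\in Q_z}p(v)$ for a unique vertex set $Q_z$ of odd size. Moreover, the sum of $p(v)$ over an even vertex set lies in $\langle S\rangle$ exactly if the set has an even number of vertices in each component of the spanning subgraph with arc set $S$. Thus \eqref{eq:l1} gives (C1), and \eqref{eq:l2} says that $Q_z\subseteq V(S)$. By~\eqref{eq:l3}, the set $Q_z\mathbin{\triangle}Q_{z'}$ is even on each $\tau$-component.

Place $z$ at the vertex $\gamma(Q_z)$ from Lemma~\ref{lem:round}. Then (C2) and (C3) hold. If $z$ contains the loop of a triple, then $Q_z$ is an odd subset of the two end vertices of $a$. It is therefore a single vertex, and \eqref{eq:l4} gives (C4).
\end{proof}

\begin{theorem}\label{thm:sr}
\SR{} can be solved in polynomial time.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:degree} and compute the embedding equations, the blocks, and their traces and anchors. Combine the embedding equations with the systems from Lemma~\ref{lem:linear}. By Lemma~\ref{lem:local}, the instance has a solution if and only if this linear system has one. Gaussian elimination decides this.
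\end{proof}

\section{Applications}
\label{sec:appl}

In Section~\ref{sec:hier} we formulate hierarchical patterns in terms of \SR{} and complete the dichotomy. Sections~\ref{sec:sefe} and~\ref{sec:levels} specialize it to simultaneous embeddings and to rules with loose colors.

\subsection{Hierarchical Patterns and the Dichotomy}
\label{sec:hier}

\begin{theorem}\label{thm:hier}
For hierarchical patterns, \PiP{} can be solved in time polynomial in the size of the graph and the pattern.
\end{theorem}
\begin{proof}
Attach a pendant common edge to every vertex. Replace each loose edge $vw$ with threshold $\tau$ by two further pendant common edges $f$ at $v$ and $f'$ at $w$, and record the demand $(f,f',\tau)$. Let $G$ be the graph of common edges, which has no isolated vertices. Let $G_1$ and $G_2$ arise from $G$ by adding the left and the right edges, respectively. We call these edges \emph{private}.

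Direct all edges arbitrarily and let $F=E(G_1)\cup E(G_2)$. The original common edges have the weights of their colors, and all other edges have weight~1. The \emph{dual} of a crossing-free drawing of $G$ has the faces as vertices, and each edge $e$ becomes an arc from the face on its left to the face on its right. It is connected, and its cycle space is the cut space of $G$, also when $G$ is disconnected. Pendant edges become loops.

Loose edges conflict neither with each other nor with private edges. Each of them can therefore be drawn exactly if the dual contains a path of sufficiently light arcs between faces at its two ends. Hence a valid drawing exists if and only if $G_1$ and $G_2$ have a \textsc{SEFE} in which the dual of $G$ satisfies all demands.

\textbf{The instance.}
Let $B$ be spanned by the cut space of $G$ and the unit vectors of the private edges, and let $\cS=\emptyset$. The graph $H$ contains disjoint copies of $G_1$ and $G_2$. In the first copy, an edge $e$ carries the step $e$ at its tail and $e^{-1}$ at its head. In the second copy it is the other way around.

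For each vertex $v$ we add a component with two vertices $v^1,v^2$, joined by one edge for each common edge at $v$. It also has a pendant edge at $v^i$ for each private edge of $G_i$ at $v$. The vertex $v^i$ forms a pipe with $v$ in the copy of $G_i$. The rules on inverse steps determine the steps in this component consistently. It is embedded planarly exactly if its parallel edges have opposite orders at $v^1$ and $v^2$. Together with the pipes, this says that the common edges at $v$ have opposite orders in the two copies.

\textbf{Equivalence.}
Given a \textsc{SEFE} that satisfies the demands, embed the copy of $G_1$ as drawn and the copy of $G_2$ as the mirror image of its drawing. Let $D$ be the dual of $G$ together with a loop for each private edge at the face containing it. Walking around a vertex traces a closed walk in $D$, so we obtain a solution.

Conversely, take a solution. The private edges are loops of $D$, so $E(G)$ forms a connected spanning subgraph $D'$ of $D$. By Lemma~\ref{lem:label}, both copies have labeled drawings. Mirror the second one. The two drawings now induce the same rotations on $G$. In both, the faces to the left and right of an edge $e$ are labeled with the tail and head of the arc $e$, respectively.

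Private edges have the same label on both sides, so in either drawing the labels pass to the faces of $G$. This maps the dual of $G$ onto $D'$, bijectively on arcs. Both digraphs are connected and have the same cycle space, so they have the same number of vertices. The map is thus an isomorphism, and the dual satisfies the demands.

Consequently, the two drawings of $G$ have the same rotations, and the same sides of edges lie on a common face. The rotations give an orientation-preserving homeomorphism between thin neighborhoods of the two drawings of $G$. It extends over the faces, because corresponding faces are spheres with holes whose boundary curves correspond. We use this homeomorphism to transfer the drawing of $G_2$ and perturb its private edges into general position. This yields the required \textsc{SEFE}. The theorem now follows from Theorem~\ref{thm:sr}.
\end{proof}

\begin{theorem}\label{thm:main}
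If every connected component of a pattern $\Pi$ is bipartite or hierarchical, then \PiP{} can be solved in polynomial time, even if $\Pi$ is part of the input. For every other pattern, \PiP{} is \NP-complete.
\end{theorem}
\begin{proof}
For each component of $\Pi$, consider the spanning subgraph formed by the edges with colors in it. If all these subgraphs have valid drawings, we can move their vertices to the same points by homeomorphisms and superimpose them. So the components can be treated separately.

For a bipartite component a valid drawing always exists. Put the vertices on the equator, and draw the edges of the two color classes in opposite hemispheres. For any other hierarchical component, apply Lemma~\ref{lem:classify} and Theorem~\ref{thm:hier}. If some component is neither bipartite nor hierarchical, hardness follows from Theorem~\ref{thm:hard}, and membership in \NP{} again follows from~\cite{SSS03}.
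\end{proof}

By Lemma~\ref{lem:classify}, we can also decide in polynomial time which case applies to a given pattern.

\subsection{Simultaneous Embedding with Fixed Edges}
\label{sec:sefe}

For graphs $G_1,\dots,G_k$ on a common vertex set, the \emph{type} of an edge $e$ is the set $\{i:e\in E(G_i)\}$. A family $\mathcal T$ of non-empty subsets of $\{1,\dots,k\}$ describes how the graphs may share edges.

\begin{cor}
\textsc{SEFE} restricted to edges with types in $\mathcal T$ can be solved in polynomial time if the intersection graph of $\mathcal T$ contains none of the four-vertex graphs $P_4$, $C_4$ and $K_{1,3}$ as an induced subgraph. Otherwise, it is \NP-complete.
\end{cor}
\begin{proof}
The pattern is the intersection graph with a loop at every color. So no component is bipartite, and (O3) cannot occur. Obstruction (O1) is an induced $P_4$ or $C_4$, and (O2) is an induced $K_{1,3}$. Apply Lemma~\ref{lem:classify} and Theorem~\ref{thm:main}.
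\end{proof}

For two graphs there are only three types, so the first case applies. In contrast, \textsc{SEFE} is \NP-complete for three graphs even if the first and the third have no edge in common.

\subsection{Importance Levels and Monochromatic Crossings}
\label{sec:levels}

\begin{cor}
Given a graph with an integer importance $s(e)$ for each edge and a bound $t$, we can decide in polynomial time whether it has a drawing in which $s(e)+s(f)\le t$ for all crossing edges $e$ and $f$.
\end{cor}
\begin{proof}
Use the importances as colors. Those above $t/2$ conflict pairwise and are common. The others are loose and do not conflict with each other. Each of them conflicts exactly with the common colors above some value, so the pattern is hierarchical.
\end{proof}

The importances $0,1,2$ with $t=1$ give \textsc{Hierarchical Partial Planarity}. The corollary thus removes both the biconnectivity assumption and the restriction to three levels from~\cite{AB19}. On the other hand, a problem can be hard although no color class has to be drawn planarly.

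\begin{cor}
Consider drawings of graphs with $k$ edge colors in which only edges of equal color may cross. Such a drawing always exists for $k\le2$. Deciding its existence is \NP-complete for every $k\ge3$.
\end{cor}
\begin{proof}
The pattern is the complete graph $K_k$ without loops. It is bipartite for $k\le2$. For $k\ge3$ it is neither bipartite nor hierarchical.
\end{proof}

\section{Conclusion}
\label{sec:concl}

We determined the complexity of every planarity notion that is defined by forbidding crossings between finitely many kinds of edges. Apart from the bipartite patterns, which can always be satisfied, the boundary is given by three obstructions on at most four colors. Without them, a pattern describes a simultaneous embedding of two graphs with bottleneck distance constraints in the dual of the common graph. We solved this problem by realizing the dual together with the rotations, which in the end leaves a linear system over $\mathbb F_2$.

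\paragraph{Open problems.}
We did not optimize the running time. Can hierarchical patterns be handled in quadratic time, like \textsc{Synchronized Planarity}? Our drawings may have many crossings between two edges, and adjacent edges may cross. Is there a similar dichotomy for simple drawings, in which any two edges share at most one point? Finally, a pattern allows arbitrarily many edges of each color. It remains open to classify \textsc{Weak Realizability} for classes of crossing relations that are not closed under duplicating edges.

\end{document}
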